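# Canonical dimension of PGLₙ beyond prime powers, and the essential dimension of quiver representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scavia's formula for the generic essential dimension of quiver representations depends on a conjecture of Colliot-Thélène, Karpenko and Merkurjev. It was known when the gcd $d$ of the dimension vector is a prime power, and when $d=6$ in characteristic zero. We prove it in characteristic zero for $d=2p^a,\ 3p^a,\ 4p^a,\ 6p^a$, and in every characteristic for $d=2p^a$. We also improve the lower bound for all remaining $d$, and prove infinitely many new cases of the conjecture itself.

## 1. Introduction

Let $k$ be a field and $Q$ a finite quiver with Euler form $\langle\ ,\ \rangle$. Let $\mathcal R_{Q,\alpha}$ be the stack of representations of dimension vector $\alpha$. The essential dimension of a representation is the least transcendence degree over $k$ of a field of definition. Its maximum over all points of $\mathcal R_{Q,\alpha}$ is $\operatorname{ed}_k\mathcal R_{Q,\alpha}$, and its maximum over dominant points is $\operatorname{ged}_k\mathcal R_{Q,\alpha}$. The vector $\alpha$ is a *Schur root* if the general representation has only scalar endomorphisms. Put
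$$s(n)=\sum_{p\mid n}\bigl(p^{v_p(n)}-1\bigr).$$

### Previous results

Scavia [Sc, Theorem 1.1] proved that for a Schur root $\alpha$ with $d=\gcd(\alpha_i)$,
$$\operatorname{ged}_k\mathcal R_{Q,\alpha}\le 1-\langle\alpha,\alpha\rangle+s(d).\tag{1}$$
He showed that equality follows from the conjecture of Colliot-Thélène, Karpenko and Merkurjev [CKM]. This conjecture says that a Brauer class $\beta$ of index $n$ has canonical dimension $\operatorname{cd}(\beta)=s(n)$.

The inequality $\operatorname{cd}(\beta)\le s(n)$ always holds. Equality is known when $n$ is a prime power (Karpenko; see [BR, Theorem 11.4] and [Ka]), and when $n=6$ in characteristic zero [CKM, Theorem 1.3]. To my knowledge no other case was known, even for generic division algebras. In all other cases the best lower bound was $\max_p(p^{v_p(n)}-1)$.

### New results

Let $c_k(n)$ be the maximum of $\operatorname{cd}(\beta)$ over all Brauer classes of index dividing $n$ over extensions of $k$. This is the canonical dimension of $\mathrm{PGL}_n$.

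Let $\Omega(m)$ be the number of prime factors of $m$, counted with multiplicity. Put $\eta_k(m)=0$ if $m\le2$ or $\operatorname{char}k>0$. Otherwise put $\eta_k(m)=2$ if $m$ has a prime factor at least $5$, and $\eta_k(m)=1$ if it does not.

**Theorem A.** Let $\alpha$ be a Schur root. Write $d=\gcd(\alpha_i)=p^am$, with $p$ prime and $p\nmid m$. Then
$$\operatorname{ged}_k\mathcal R_{Q,\alpha}\ \ge\ 1-\langle\alpha,\alpha\rangle+(p^a-1)+\Omega(m)+\eta_k(m).$$
In particular, **equality holds in (1)** if $\operatorname{char}k=0$ and $m\in\{1,2,3,4,6\}$, and in every characteristic if $m\le 2$.

By Proposition 2.2, this follows from the next theorem.

**Theorem B.** If $n=p^am$ with $p\nmid m$, then $c_k(n)\ge p^a-1+\Omega(m)+\eta_k(m)$. In particular, $c_k(n)=s(n)$ in the cases just listed.

The main geometric result applies to every Brauer class.

**Theorem C.** Let $\operatorname{char}k=0$, and let $\beta\in\operatorname{Br}(k)$ have period $p^am$ with $p\nmid m$. Let $Y$ be a smooth projective geometrically rationally connected variety whose function field splits $\beta$. Then
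$$\dim Y\ \ge\ p^a-1+\min\{3,\lceil\log_2m\rceil\}.$$
The same lower bound holds for $\operatorname{cd}(\beta)$.

So the conjecture of [CKM] holds in characteristic zero whenever period and index both equal $p^am$ with $m\in\{2,3,6\}$. For example, it holds for every division algebra of degree $10$, $14$, $15$, $21$ or $30$.

In characteristic zero, Theorems A and B give exact values for all $d,n\le 34$. I do not prove the full conjecture. The first undecided value is $c_k(35)\in\{9,10\}$, where the previous lower bound was $6$.

Scavia proved $\operatorname{ed}=\operatorname{ged}$ for quivers with a loop at every vertex, and on the fundamental region of the wild Kronecker quivers [Sc, Theorems 1.2 and 1.4]. In those cases Theorem A also applies to $\operatorname{ed}_k\mathcal R_{Q,\alpha}$. For example, pairs of $15\times15$ matrices up to simultaneous conjugation have essential dimension exactly $232$ in characteristic zero.

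### Method

If $Y$ splits a class of period $p^a$, every coherent sheaf on $Y$ with support of dimension less than $p^a-1$ has Euler characteristic divisible by $p$. So when $\dim Y\le p^a+1$, Riemann–Roch modulo $p$ on $Y$ looks like Riemann–Roch on a surface. The key step, Proposition 4.2, shows that this persists through the minimal model program, although $\dim Y$ is arbitrarily large. This bounds the divisibility of the canonical class on the resulting Fano varieties, and hence the part of the period prime to $p$.

Several ingredients come from earlier work.

- The reduction to unirational varieties and the use of divisibility of the canonical class come from [CKM], where $Y$ is a surface.
- Divisibility of Euler characteristics is studied in [ELW] and [Ha], and is applied to Amitsur groups in [DS].
- Lemma 4.1 is a form of the Kawamata–Shokurov method.
- Proposition 2.3 is in the spirit of the valuation arguments of [BuR].

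## 2. Canonical dimension and valuations

In this section the characteristic is arbitrary. Let $\beta\in\operatorname{Br}(F)$. Let $X$ be a smooth projective geometrically integral variety that has a point over exactly those fields that split $\beta$, for instance a Severi–Brauer variety. By [KM, Corollary 4.6] and [Me, §4], $\operatorname{cd}(\beta)$ equals each of the following:

- the least dimension of the image of a rational map $X\dashrightarrow X$;
- the least transcendence degree of a splitting field $F\subset E\subset F(X)$;
- the least $c$ such that every splitting field contains a splitting field of transcendence degree at most $c$ over $F$.

In particular, $\operatorname{cd}$ does not increase under field extension.

We use two facts about a valuation on a finitely generated extension $E/F$ that is trivial on $F$. If $E$ splits $\beta$, so does the residue field $\bar E$, because $X$ is proper. If the valuation is nontrivial, then $\operatorname{trdeg}_F\bar E\le\operatorname{trdeg}_FE-1$.

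**Lemma 2.1.** Canonical dimension is unchanged by a finitely generated purely transcendental extension.

*Proof.* Suppose $F(x)\subset E\subset F(X)(x)$ splits $\beta$. The residue field of $E$ for the $x$-adic valuation splits $\beta$ and lies in $F(X)$. Its transcendence degree over $F$ is at most $\operatorname{trdeg}_{F(x)}E$. ∎

The next statement is essentially in [Sc]. We include a proof.

**Proposition 2.2.** For a Schur root $\alpha$ with $d=\gcd(\alpha_i)$,
$$\operatorname{ged}_k\mathcal R_{Q,\alpha}=1-\langle\alpha,\alpha\rangle+c_k(d).$$

*Proof.* Let $G=\prod_i\mathrm{GL}_{\alpha_i}$ and $\bar G=G/\mathbb G_m$. The group $\bar G$ acts generically freely on the vector space of representations. So a dense invariant open subset $U$ is a $\bar G$-torsor over a variety $B$ of dimension $1-\langle\alpha,\alpha\rangle$. Let $K=k(B)$, and let $\gamma\in\operatorname{Br}(K)$ be the boundary class of the generic torsor.

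By Hilbert's Theorem 90, this torsor has a point over $L\supset K$ exactly when $\gamma_L=0$. Its $L$-points then form a single $G(L)$-orbit. Hence a dominant representation over $L$ descends to a subfield exactly when that subfield contains $K$ and splits $\gamma$. Therefore $\operatorname{ged}_k\mathcal R_{Q,\alpha}=\dim B+\operatorname{cd}(\gamma)$.

The projections $\bar G\to\mathrm{PGL}_{\alpha_i}$ show that $\operatorname{ind}\gamma$ divides $d$. So $\operatorname{cd}(\gamma)\le c_k(d)$.

Conversely, let $\beta\in\operatorname{Br}(F)$ have index dividing $d$. The block diagonal map $\mathrm{PGL}_d\to\bar G$ gives a $\bar G$-torsor $P$ over $F$ with boundary class $\beta$. The twist $U_P=(P\times U)/\bar G$ is open in an affine space over $F$, and it dominates $B$. The torsor $P\times U\to U_P$ is the pullback both of $P$ and of $U\to B$. So $\beta$ and $\gamma$ agree over $F(U_P)$, and Lemma 2.1 gives $\operatorname{cd}(\gamma)\ge\operatorname{cd}(\beta)$. ∎

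**Proposition 2.3.** For every $n$ and every prime $q$, we have $c_k(nq)\ge c_k(n)+1$.

*Proof.* Choose a central simple algebra $\mathcal A$ of degree $n$ over a field $F_0\supset k$ whose class $\beta$ has $\operatorname{cd}(\beta)=c_k(n)$. Let $L=F_0(x_1,\dots,x_q)$, and let $F$ be the fixed field of the cyclic permutation of the variables. Let $\lambda\in H^1(F,\mathbb Z/q)$ be the character of $L/F$. By Lemma 2.1, $\operatorname{cd}(\beta_L)=c_k(n)$.

The class $\gamma=\beta+(\lambda,t)\in\operatorname{Br}F(t)$ has index dividing $nq$. We show that $\operatorname{cd}(\gamma)\ge c_k(n)+1$.

Let $N$ be the function field of the Severi–Brauer variety of $\mathcal A\otimes(\lambda,u)$ over $F(u)$. Then $F$ is algebraically closed in $N$. Also $NL=L(X)(u)$, where $X=\mathrm{SB}(M_q(\mathcal A))$. Embed $F(t)$ in the rational function field $N(\pi)$ by $t=u\pi^q$.

The field $N(\pi)$ splits $\gamma$. So it contains a splitting field $E\supset F(t)$ with $\operatorname{trdeg}_{F(t)}E\le\operatorname{cd}(\gamma)$. Let $v$ be the $\pi$-adic valuation. The residue field $\bar E\subset N$ satisfies $\operatorname{trdeg}_F\bar E\le\operatorname{cd}(\gamma)$.

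Suppose $v(E^*)=q\mathbb Z$. Then $t$ is a uniformizer of $E$, and $\gamma_E$ has residue $\lambda_{\bar E}\ne0$. This contradicts $\gamma_E=0$. So there is $z\in E$ with $v(z)=1$. The residue $u'$ of $t/z^q$ lies in $\bar E\cap uN^{*q}$.

The field $EL$ splits $\beta_L$, hence so does its residue field $\bar EL\subset L(X)(u)$. The $u$-adic valuation of $u'$ is $1$ modulo $q$, so this valuation is nontrivial on $\bar EL$. Its residue field on $\bar EL$ is a splitting field of $\beta_L$ inside $L(X)$. Therefore
$$c_k(n)\le\operatorname{trdeg}_L\bar EL-1\le\operatorname{cd}(\gamma)-1.\qquad∎$$

## 3. Euler characteristics modulo p

In §§3–6 all fields have characteristic zero, and the prime $p$ is fixed. Varieties are integral. Subvarieties are closed and need not be geometrically integral. "Rationally connected" means geometrically integral and geometrically rationally connected.

Let $X$ be a projective scheme over a field $K$, and let $G_0(X)$ be the Grothendieck group of coherent sheaves. Call a closed subset $Z\subset X$ **negligible** if $p\mid\chi(\mathcal F)$ for every coherent sheaf $\mathcal F$ supported on $Z$. By dévissage, it suffices to check this for the structure sheaves of the subvarieties of $Z$.

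Closed subsets and finite unions of negligible sets are negligible. So are their preimages under morphisms of projective schemes. If $Z$ is negligible, then $\chi\bmod p$ factors through $G_0(X\setminus Z)$, by the localization sequence.

Call a subvariety $W$ **critical** if $p\nmid\chi(\mathcal O_W)$ and all its proper closed subsets are negligible. Every non-negligible closed set contains a critical subvariety. If $W$ is critical, $f:X'\to W$ is projective and $\mathcal F$ is coherent on $X'$, then
$$\chi(\mathcal F)\equiv\chi(\mathcal O_W)\cdot\chi_{K(W)}\bigl(\mathcal F_{K(W)}\bigr)\pmod p.\tag{2}$$
Indeed, the last factor is the rank of $f_*[\mathcal F]\in G_0(W)$, and classes of rank zero come from proper closed subsets.

Let $\delta(X)$ be the least dimension of a non-negligible subvariety of $X$, or $\infty$ if there is none.

**Lemma 3.1.** Let $Y$ be a smooth projective variety.

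1. If there is a rational map from $Y$ to a projective scheme $X$, then $\delta(X)\le\delta(Y)$.
2. If $X\to Y$ is a surjective morphism of projective varieties with generic fibre $V$, then $\delta(X)\le\delta(Y)+\delta(V)$. Here $\delta(V)$ is computed over $K(Y)$.
3. If $K(Y)$ splits a class $\beta\in\operatorname{Br}K$ of period divisible by $p^a$, then $\delta(Y)\ge p^a-1$.

*Proof.* In parts 1 and 2 we may assume that the right-hand sides are finite. Take a critical $W\subset Y$ of dimension $\delta(Y)$. The regular local ring $\mathcal O_{Y,W}$ is dominated by a valuation ring of $K(Y)$ with residue field $K(W)$.

*Part 1.* The valuative criterion gives a point of $X(K(W))$. The closure of its graph is birational to $W$, so it is non-negligible by (2). Its image in $X$ is then non-negligible, of dimension at most $\delta(Y)$.

*Part 2.* Take a critical $V_0\subset V$ of dimension $\delta(V)$. Apply the valuative criterion to the relative Hilbert scheme. This gives a closed subscheme of the fibre $X_{K(W)}$ with the same Hilbert polynomial as $V_0$. Its closure in $X\times_YW$ has dimension $\delta(Y)+\delta(V)$, and is non-negligible by (2).

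*Part 3.* By part 1 we may assume that $Y$ is a Severi–Brauer variety of $\beta$. Let $W\subset Y$ be any subvariety, and put $P(j)=\chi(W_{\bar K},\mathcal O(j))$. The Galois group acts semilinearly on $H^i(W_{\bar K},\mathcal O(j))$ up to a $2$-cocycle of class $\pm j\beta$. Taking determinants gives $P(j)\cdot j\beta=0$. Hence $p\mid P(j)$ for $0<j<p^a$.

If $\dim W<p^a-1$, the $(p^a-1)$-st finite difference of $P$ vanishes. It follows that $p$ divides $P(0)=\chi(\mathcal O_W)$. ∎

By part 1, $\delta$ is a birational invariant of smooth projective varieties. For a variety $V$ with a smooth projective model $Y$ such that $\chi(\mathcal O_Y)=1$, define
$$e(V)=\dim Y-\delta(Y)\ \ge0.$$
This applies to rationally connected varieties and to terminal Fano varieties. Every closed subset of $Y$ of codimension greater than $e(V)$ is negligible.

## 4. The minimal model program when e ≤ 2

We use equivariant resolution of singularities and the following two standard results. Prime divisors, $\mathbb Q$-factoriality and Picard ranks are taken over the ground field.

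**(MMP)** A smooth projective rationally connected variety of positive dimension is birational to a terminal Mori fibre space. For a projective resolution $Y\to V$, some sequence of divisorial contractions and flips over $V$ ends with a variety whose canonical divisor is nef over $V$ [BCHM, Corollaries 1.3.3 and 1.4.2]. These statements also hold over nonclosed fields and equivariantly for a finite group; see [Pr].

**(KV)** Let $g:Y\to T$ be projective with $Y$ smooth. If $L$ is a $g$-nef and $g$-big $\mathbb Q$-divisor whose fractional part has simple normal crossing support, then $R^ig_*\mathcal O(K_Y+\lceil L\rceil)=0$ for $i>0$. If $X$ is projective and klt, and $D$ is a $\mathbb Q$-Cartier Weil divisor with $D-K_X$ nef and big, then $H^i(X,\mathcal O(D))=0$ for $i>0$ [KMM, §1-2].

### A local lemma

Let $f:X\to T$ be a projective birational morphism of normal varieties. Assume that $X$ is $\mathbb Q$-factorial and klt, and that $-K_X$ is $f$-nef. Let $w\in T$ be a point other than the generic point, with local ring $(R,\mathfrak m)$ and residue field $\kappa$. Put $X_R=X\times_T\operatorname{Spec}R$. Its closed fibre $\Phi$ is connected.

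For a nonzero local section $u$ of $\mathcal O(D)$, write $D_u=D+\operatorname{div}u\ge0$.

**Lemma 4.1.** There is a nonempty reduced closed subscheme $S\subset\Phi$ with the following properties. For a Weil divisor $D$ on $X$, let $J(D)\subset\mathcal O_{X_R}(D)$ consist of $0$ and the local sections $u$ such that $\operatorname{Supp}D_u$ contains $S$ on the domain of $u$. Then $\mathcal G_D=\mathcal O_{X_R}(D)/J(D)$ is a coherent $\mathcal O_S$-module, equal to $\mathcal O_S(D)$ wherever $D$ is Cartier. The integers $\psi(D)=\chi_\kappa(\mathcal G_D)$ satisfy:

1. $\psi(0)=1$.
2. If $\dim\Phi>0$, $-D$ is $f$-ample and $D-K_X$ is $f$-nef, then $\psi(D)=0$.
3. If $D$ is $f$-numerically trivial and $\psi(D)\neq0$, then $D$ is principal on $X_R$.
4. Suppose that $S=E\cap X_R$ for a prime divisor $E$. If $\dim\Phi>0$ and both $-D$ and $D-K_X-E$ are $f$-ample, then $\psi(D)=0$.

*Proof.* Let $\mu:\tilde X\to X_R$ be a log resolution with $\mathfrak m\mathcal O_{\tilde X}=\mathcal O(-M)$. The divisor $-M$ is globally generated, hence nef over $R$. For a prime divisor $P$ on $\tilde X$, put
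$$a_P=1+\operatorname{ord}_P(K_{\tilde X}-\mu^*K_X)>0.$$

Let $\Gamma\ge0$ be a $\mathbb Q$-divisor supported on $\operatorname{Supp}M$. Define
$$J_\Gamma(D)=\mu_*\mathcal O\bigl(K_{\tilde X}+\lceil\mu^*(D-K_X)-\Gamma\rceil\bigr).$$
Its nonzero sections are the sections $u$ of $\mathcal O(D)$ such that
$$\operatorname{ord}_P\mu^*D_u+a_P-\operatorname{ord}_P\Gamma>0\tag{3}$$
for all $P$ meeting the preimage of the domain of $u$. If $\mu^*(D-K_X)-\Gamma$ is nef over $R$, then $J_\Gamma(D)$ has no higher cohomology. This follows from (KV) for the birational morphisms $\mu$ and $f\mu$, for which bigness is automatic.

Let $c=\min a_P/\operatorname{ord}_PM$, taken over the components $P$ of $M$. Let $S$ be the union of the images $\mu(P)$ of the components attaining the minimum. By (3),
$$J_0(D)=\mathcal O(D),\qquad J_{cM}(D)=J(D).$$
So $J(D)$ is coherent. It contains $I_S\cdot\mathcal O(D)$, with equality where $D$ is Cartier.

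If $D-K_X$ is $f$-nef, neither $\mathcal O(D)$ nor $J(D)$ has higher cohomology. In that case
$$\psi(D)=\dim_\kappa\bigl(H^0(X_R,\mathcal O(D))/H^0(X_R,J(D))\bigr).\tag{4}$$

*Part 1.* For $D=0$ the quotient in (4) is $R/\mathfrak m$.

*Part 2.* For a global section $u$, the divisor $D_u$ is negative on every curve in $\Phi$. So it contains $\Phi$, which is connected and of positive dimension. The quotient in (4) is therefore zero.

*Part 3.* By (4), some global section $u$ has $\Phi\not\subset\operatorname{Supp}D_u$. An effective $f$-numerically trivial divisor either contains the connected fibre or is disjoint from it. So $D_u$ is disjoint from $\Phi$. Since $X_R$ is proper over the local ring $R$, this forces $D_u=0$ on $X_R$.

*Part 4.* Here $J(D)=\mathcal O(D-E)$. This sheaf has no higher cohomology, since $D-E-K_X$ is $f$-ample.

Let $b$ be the least order of vanishing along $E$ of an element of $\mathfrak m$. The strict transform of $E$ attains the minimum defining $c$, so $cb=1$. Also $M\ge b\mu^*E$. Hence $\operatorname{ord}_P\mu^*E\le c\operatorname{ord}_PM\le a_P$ for every $P$. By (3), $J_{(1-\epsilon)\mu^*E}(D)=\mathcal O(D)$ for small rational $\epsilon>0$.

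The divisor $D-K_X-(1-\epsilon)E$ is $f$-ample for small $\epsilon$. So $\mathcal O(D)$ has no higher cohomology either. Thus (4) holds, and we conclude as in part 2. ∎

### Propagation through the program

A function from an abelian group to $\mathbb F_p$ has *degree at most $j$* if all its $(j+1)$-fold finite differences vanish. For $j<0$ this means that the function is zero.

Let $X$ be a normal projective variety, and let $N(D)$ be the closed set where a Weil divisor $D$ is not Cartier. Consider the following condition.

**(G1)** $N(D)$ is negligible for every Weil divisor $D$.

Under (G1), the formula
$$\chi(\mathcal F;D)=\chi(\mathcal F\otimes\mathcal O(D))\bmod p$$
is additive in $\mathcal F$, because it can be computed in $G_0(X\setminus N(D))$. So $\chi(\xi;D)$ is defined for all $\xi\in G_0(X)$.

Let $F^jG_0(X)$ be the subgroup generated by sheaves supported in codimension at least $j$. For a fixed $e\in\{0,1,2\}$, consider a second condition.

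**(G2)** For $j=0,1,2$ and $\xi\in F^jG_0(X)$, the function $D\mapsto\chi(\xi;D)$ has degree at most $e-j$.

**Proposition 4.2.** Let $Y$ be a smooth projective variety with $\chi(\mathcal O_Y)=1$ and $e=e(Y)\le2$. Every variety obtained from $Y$ by finitely many $K$-negative extremal divisorial contractions and flips satisfies (G1) and (G2).

*Proof.* On $Y$, condition (G1) is trivial. Multiplication by $[\mathcal O(D)]-1$ sends $F^jG_0(Y)$ into $F^{j+1}G_0(Y)$, and $\chi\equiv0$ on $F^{e+1}G_0(Y)$. This gives (G2).

Now suppose that $X$ is $\mathbb Q$-factorial and terminal and satisfies both conditions. Let $f:X\to T$ be a birational $K$-negative extremal contraction. Let $X'$ be $T$ if $f$ is divisorial, and the flip of $f$ otherwise. Let $Z\subset T$ be the image of the exceptional locus. Both $X$ and $X'$ are isomorphic to $T$ over $T\setminus Z$.

**Case 1: $Z$ is negligible.** Subvarieties of $X'$ lying over $Z$ are negligible. Let $W'\subset X'$ be any other subvariety, and let $D'$ be a Weil divisor on $X'$. Let $W$ and $D$ be their strict transforms on $X$.

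The pushforwards to $G_0(T)$ of $\mathcal O_W\otimes\mathcal O(D)$ and $\mathcal O_{W'}\otimes\mathcal O(D')$ agree outside $Z$. So their Euler characteristics agree modulo $p$. In particular $\chi(\mathcal O_W)\equiv\chi(\mathcal O_{W'})$. Moreover, $W'\subset N(D')$ implies $W\subset N(D)$. Both conditions follow for $X'$.

**Case 2: $Z$ contains a critical subvariety $W$.** Apply Lemma 4.1 at the generic point $w$ of $W$. The fibre over $w$ has positive dimension. Let $\bar S$ be the reduced closure of $S$ in $X$.

Let $\bar{\mathcal G}_D$ be the quotient of $\mathcal O_{\bar S}\otimes\mathcal O_X(D)$ by the sections that map to zero in $\mathcal G_D$. It is a coherent extension of $\mathcal G_D$, and it equals $\mathcal O_{\bar S}(D)$ outside $N(D)$. By (G1) and (2),
$$\chi(\mathcal O_{\bar S};D)\equiv\chi(\bar{\mathcal G}_D)\equiv\chi(\mathcal O_W)\,\psi(D)\pmod p.\tag{5}$$

*Step 1: $f$ is divisorial.* We have $\psi(0)=1$ and $\psi(K_X)=0$, so the function (5) is not constant. Since $e\le2$, condition (G2) forces $\bar S$ to have codimension one. Thus $f$ is divisorial, and its exceptional locus is a prime divisor $E$. The inclusions $\bar S\subset f^{-1}(W)\subset E$ give $\bar S=E$ and $Z=W$. By (G2) again, $\psi\bmod p$ has degree at most one.

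*Step 2: pullbacks of Weil divisors are integral.* Define $\tau(D)\in\mathbb Q$ by requiring $D-\tau(D)E$ to be $f$-numerically trivial. The divisor $-E$ is $f$-ample, and $\tau(K_X)>0$. So part 4 of Lemma 4.1 gives
$$\psi(D)=0\quad\text{whenever }0<\tau(D)\le1.\tag{6}$$
Suppose that $\tau(D)\notin\mathbb Z$ for some Weil divisor $D$. Replacing $D$ by $\pm D+jE$, we may assume $0<\tau(D)\le\frac12$. Then $\psi(0)-2\psi(D)+\psi(2D)=1$. This is impossible, since $\psi\bmod p$ has degree at most one.

So $\tau$ is integer valued. Hence $f^*D'$ is an integral Weil divisor for every Weil divisor $D'$ on $T$.

*Step 3: (G1) holds on $T$.* Put $D=f^*D'$. By (6) and the bound on the degree,
$$\psi(D)\equiv\psi(D+E)-\psi(E)+\psi(0)=1\pmod p.$$
By part 3 of Lemma 4.1, $D$ is principal on $X_R$. So $D'$ is Cartier at $w$. Thus $N(D')\cap W$ is a proper closed subset of $W$, and is negligible.

A critical subvariety of $N(D')$ therefore cannot lie in $W$. Its strict transform would lie in $N(D)$ and be non-negligible by (2). This contradicts (G1) on $X$. So $N(D')$ is negligible.

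*Step 4: (G2) holds on $T$.* The projection formula outside $N(D')$ gives
$$\chi(f_*\xi;D')=\chi(\xi;f^*D').$$
It therefore suffices to show, for $j\le2$, that $F^jG_0(T)$ is contained in $f_*F^jG_0(X)$ modulo classes with negligible support. We check this for the generators $[\mathcal O_{W'}]$ by induction on $\dim W'$.

If $W'\not\subset W$, use the structure sheaf of its strict transform. If $W'\subsetneq W$, then $W'$ is negligible. If $W'=W$, use
$$\xi=[\mathcal O_E]-[\bar{\mathcal G}_E].$$
Both sheaves have rank one on $E$, so $\xi\in F^2G_0(X)$. The class $f_*\xi$ has rank $\psi(0)-\psi(E)=1$ on $W$. So it differs from $[\mathcal O_W]$ by a class with negligible support. ∎

### Fano varieties

Let $V$ be a geometrically integral terminal Fano variety of positive dimension. Let $\Lambda(V)\subset\operatorname{Cl}(V)$ consist of the classes that are $\mathbb Q$-linearly equivalent to a rational multiple of $K_V$. These classes are $\mathbb Q$-Cartier.

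The group $\operatorname{Cl}(V)$ is finitely generated, because a resolution of $V$ has $H^1(\mathcal O)=0$. So $\Lambda(V)$ is finitely generated of rank one. Let $\deg:\Lambda(V)\to\mathbb Z$ be the surjection for which $r(V):=\deg(-K_V)$ is positive.

**Proposition 4.3.** Suppose that $e=e(V)\le2$, and write $r=r(V)$.

1. We have $r\le e+1$, and the torsion subgroup of $\Lambda(V)$ is a $p$-group. In particular, $|\Lambda(V)/\mathbb ZK_V|$ is $r$ times a power of $p$.
2. If $e=1$, $r=2$ and $\deg H=1$, then $H^0(V,\mathcal O(H))\ne0$.
3. If $e\le1$, then closed subsets of $V$ of codimension greater than $e$ are negligible.

*Proof.* Run the minimal model program over $V$ on a resolution. We obtain $f:X\to V$ with $K_X$ nef over $V$. Since $V$ is terminal, the negativity lemma shows that $f$ is small. So $K_X=f^*K_V$, and we may identify Weil divisors on $X$ and $V$.

By Proposition 4.2, the function $\varphi(D)=\chi(X,\mathcal O(D))\bmod p$ has degree at most $e$. By (KV), for $D\in\Lambda(V)$,
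$$\varphi(D)\equiv h^0(V,\mathcal O(D))\quad\text{if }\deg D>-r.$$

*Part 1.* Take $H$ of degree one. Then $\varphi(0)=1$, and $\varphi(-jH)=0$ for $0<j<r$. A function on $\mathbb Z$ of degree at most $e$ with $e+1$ consecutive zeros is identically zero. Hence $r\le e+1$.

A function $\mathbb Z\to\mathbb F_p$ of degree at most $2$ is periodic with period $p^2$, because $(x-1)^{p^2}\equiv x^{p^2}-1$ modulo $p$. So a torsion class $D$ has $\varphi(p^2D)=1$. Then $p^2D$ is effective and numerically trivial, hence zero in $\operatorname{Cl}(V)$.

*Part 2.* We use this part only for odd $p$, and we assume from here on that $p$ is odd in its statement. Then $\varphi(H)=2\varphi(0)-\varphi(-H)=2\ne0$.

*Part 3.* Suppose that $W\subset V$ is critical of codimension at least $e+1$. Since $f$ is small and $e+1\le2$, the set $f^{-1}(W)$ also has codimension at least $e+1$. It is negligible by (G2). But part 1 of Lemma 4.1 and (2) give a non-negligible closed subset $\bar S\subset f^{-1}(W)$, a contradiction. ∎

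## 5. Proof of Theorem C

We first construct a tower that will also be used in §6. Let $Y$ be a smooth projective rationally connected variety over $K$, with an action of a finite group $A$, possibly trivial. Apply (MMP) to $Y$, then to a resolution of the base of the Mori fibre space, and so on. This gives $A$-stable fields
$$K=K_0\subset K_1\subset\dots\subset K_\ell=K(Y),\qquad K_i=K_{i-1}(V_i).\tag{7}$$
Each $V_i$ is a geometrically integral terminal Fano variety over $K_{i-1}$ with a semilinear action of $A$, and
$$\operatorname{Cl}(V_i)^A\subset\Lambda(V_i).$$

To see the inclusion, take a divisor with invariant class and sum the translates of its closure in the Mori fibre space. The sum is $\mathbb Q$-Cartier and relatively numerically proportional to the canonical divisor. It remains to note that numerically trivial $\mathbb Q$-Cartier divisors on $V_i$ are torsion.

Part 2 of Lemma 3.1, applied to smooth models, gives
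$$\sum_ie(V_i)\le e(Y).\tag{8}$$
This inequality also holds after any extension of the ground field.

Now take $k$, $Y$ and $\beta$ as in Theorem C, and form (7) with $A$ trivial. Let $\beta'$ be the prime-to-$p$ part of $\beta$, which has period $m$. Choose a splitting field $k'/k$ of $\beta'$ of degree prime to $p$. Write $Y'$ and $V_i'$ for the base changes along $k'/k$. The period of $\beta_{k'}$ is $p^a$. So part 3 of Lemma 3.1 gives
$$\dim Y\ge p^a-1+e(Y').$$
If $e(Y')\ge3$, we are done. Assume $e(Y')\le2$.

Let $m_i$ be the period of $\beta'$ over $K_i$, so that $m_0=m$ and $m_\ell=1$. The class $\gamma_i=m_i\beta'\in\operatorname{Br}K_{i-1}$ has order $m_{i-1}/m_i$ and is split by $K_i$. The Hochschild–Serre spectral sequence for the smooth locus of $V_i$ gives an exact sequence
$$0\to\operatorname{Cl}(V_i)\to\operatorname{Cl}(\bar V_i)^{\mathrm{Gal}}\xrightarrow{\ \partial\ }\operatorname{Br}K_{i-1}\to\operatorname{Br}K_i,$$
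where $\bar V_i$ is the base change to an algebraic closure of $K_{i-1}$.

The group $\partial^{-1}\langle\gamma_i\rangle$ surjects onto $\langle\gamma_i\rangle$, and $K_{V_i}$ lies in the kernel. Its elements are defined on $V_i'$, because $k'$ splits $\beta'$. Each of them has a nonzero multiple in $\operatorname{Cl}(V_i)=\Lambda(V_i)$, so they lie in $\Lambda(V_i')$.

Thus $\langle\gamma_i\rangle$ is a subquotient of $\Lambda(V_i')/\mathbb ZK_{V_i'}$. Its order is prime to $p$, so Proposition 4.3 gives $m_{i-1}/m_i\le e(V_i')+1$. By (8),
$$m\le\prod_i\bigl(e(V_i')+1\bigr)\le2^{e(Y')}.$$
This proves the bound on $\dim Y$.

Finally, let $X$ be a Severi–Brauer variety of $\beta$, and choose a rational map $X\dashrightarrow X$ with image of dimension $\operatorname{cd}(\beta)$. A resolution of the closure of the image is geometrically unirational, hence rationally connected. Its function field splits $\beta$. So the same bound holds for $\operatorname{cd}(\beta)$. ∎

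## 6. The case m = 4

For $m=4$, Theorem C falls one short of $s(n)$. We close the gap for $c_k(n)$ using a group action. In this section $p$ is odd, and all fields contain $\zeta=\sqrt{-1}$.

**Lemma 6.1.** Let $W$ be a projective $K$-variety with $H^0(\mathcal O_W)=K$ and $H^i(\mathcal O_W)=0$ for $i>0$. Suppose that all its proper closed subsets are negligible. Then every finite $2$-group of $K$-automorphisms of $W$ is trivial.

*Proof.* Suppose that $\pi:W\to Z$ is the quotient by a nontrivial involution. Then $\pi_*\mathcal O_W=\mathcal O_Z\oplus\mathcal N$, where $\mathcal N$ has rank one, $\chi(\mathcal O_Z)=1$ and $\chi(\mathcal N)=0$.

A critical proper subvariety of $Z$ would be covered with degree $1$ or $2$ by a proper subvariety of $W$. That subvariety would be non-negligible by (2). So there is none, and $Z$ itself is critical. Now (2) gives $\chi(\mathcal N)\equiv\chi(\mathcal O_Z)$, a contradiction. ∎

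**Lemma 6.2.** Let $V$ be a geometrically integral terminal Fano variety over $K$ with $e(V)=1$. Let $G\subset\operatorname{Aut}_K(V)$ be a finite $2$-group that preserves an effective Weil divisor $D\sim_{\mathbb Q}-\frac12K_V$. Then $G$ is cyclic.

*Proof.* Let $c\le1$ be the log canonical threshold of $D$. Then $(V,cD)$ is log canonical and $-(K_V+cD)$ is ample. We use two theorems of Ambro and Fujino, applied over $\bar K$ [Fu, Theorems 8.1 and 9.1]:

- for every reduced union $W$ of log canonical centres of such a pair, $H^i(V,I_W)=0$ for $i>0$;
- an intersection of log canonical centres is a union of log canonical centres.

By the first theorem, every nonempty union $W$ of centres that is defined over $K$ has $H^0(\mathcal O_W)=K$ and no higher cohomology. So $W$ is connected and non-negligible. By part 3 of Proposition 4.3, it has codimension one.

Let $W$ be the union of all the centres. If $W$ were reducible over $K$, two of its components would meet in a nonempty union of centres of codimension at least two. We have just excluded this. So $W$ is a $G$-stable prime divisor, and its proper closed subsets are negligible.

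By Lemma 6.1, $G$ acts trivially on $W$. It therefore acts faithfully on the cotangent line of the discrete valuation ring $\mathcal O_{V,W}$. Hence $G$ embeds in $K(W)^*$ and is cyclic. ∎

Let $A=(\mathbb Z/4)^2$ act on $\mathbb P^3_F$ through the matrix $g=\operatorname{diag}(1,\zeta,\zeta^2,\zeta^3)$ and the cyclic permutation matrix $h$. Let $\theta\in H^2(A,F^*)$ be the class of this projective representation. It has order $4$, and its commutator pairing is nondegenerate. We need two facts.

**(a)** *The class $\theta$ restricts to zero on $2A$. The class $2\theta$ restricts to zero on every subgroup of index two.*

The matrices $g^2$ and $h^2$ are commuting involutions, which proves the first claim. A subgroup of index two has the form $\langle\sigma,\tau^2\rangle$ for a basis $\sigma,\tau$ of $A$. Lifts in $\langle g,h\rangle$ satisfy $\tilde\sigma^4=\pm1$, $\tilde\tau^4=\pm1$ and $[\tilde\sigma,\tilde\tau^2]=-1$. These signs disappear in the tensor square.

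**(b)** *Let $A$ act on a field $E$, fixing pointwise a subfield $F$ that is algebraically closed in $E$. If $\gamma\in H^2(A,F^*)$ dies in $H^2(A,E^*)$, then the kernel of the action lies in the radical of the commutator pairing of $\gamma$.*

Write a cocycle for $\gamma$ as $c(\sigma,\tau)=b_\sigma\,\sigma(b_\tau)/b_{\sigma\tau}$, with all $b_\sigma\in E^*$. If $\sigma$ acts trivially on $E$, then $b_\sigma^4=\prod_{j=0}^3c(\sigma,\sigma^j)\in F$. So $b_\sigma\in F$. Hence $c(\sigma,\tau)=c(\tau,\sigma)$ for all $\tau$.

**Proposition 6.3.** Let $Y$ be a smooth projective rationally connected $F$-variety with an action of $A$ and an equivariant rational map to $\mathbb P^3$. Then $e(Y)\ge3$.

*Proof.* Homogeneous coordinates of the rational map show that $\theta$ dies in $H^2(A,F(Y)^*)$. By (b), the action on $Y$ is faithful.

Suppose that $e(Y)\le2$, and form the equivariant tower (7). For each $i$ there is an exact sequence
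$$\operatorname{Cl}(V_i)^A\xrightarrow{\ \partial\ }H^2(A,K_{i-1}^*)\to H^2(A,K_i^*).$$
It comes from the exact sequence $1\to K_{i-1}^*\to K_i^*\to\operatorname{Div}V_i\to\operatorname{Cl}V_i\to0$ and the vanishing of $H^1$ of a permutation module. The class $\partial D$ is the obstruction to linearizing $\mathcal O(D)$. In particular $\partial K_{V_i}=0$.

Let $m_i$ be the order of $\theta$ in $H^2(A,K_i^*)$, so that $m_0=4$ and $m_\ell=1$. The class $\gamma_i=m_i\theta\in H^2(A,K_{i-1}^*)$ has order $m_{i-1}/m_i$ and lies in the image of $\partial$. By Proposition 4.3, this order divides $r(V_i)$, and $r(V_i)\le e(V_i)+1\le3$.

Combining this with (8), we find exactly two indices $i<j$ at which the order drops. At these two indices $e=1$ and $r=2$, with $\gamma_i=2\theta$ and $\gamma_j=\theta$. At every other index $e=0$. We record the consequences for a subgroup $G\subset A$ that acts trivially on $K_{l-1}$.

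*(I) If $l\notin\{i,j\}$, then $G$ acts trivially on $K_l$.*

This follows from part 3 of Proposition 4.3 and Lemma 6.1.

*(II) If $l\in\{i,j\}$ and $\gamma_l|_G=0$, then $G$ acts on $K_l$ through a cyclic group.*

Choose $H\in\operatorname{Cl}(V_l)^A$ with $\partial H=\gamma_l$. If $\deg H$ were even, $H$ would differ from a multiple of $K_{V_l}$ by a torsion class of odd order. This is impossible, since $\gamma_l$ has order two. So after adding a multiple of $K_{V_l}$, we may assume $\deg H=1$.

By part 2 of Proposition 4.3, $H^0(\mathcal O(H))\ne0$. Since $\gamma_l|_G=0$, the group $G$ acts linearly on this space. It has a common eigenvector, because $G$ is abelian of exponent dividing $4$ and $\zeta\in F$. The divisor of the eigenvector is $G$-stable, so Lemma 6.2 proves (II).

We now derive a contradiction. By (I), $A$ acts trivially on $K_{i-1}$. Let $A_0$ be the kernel of its action on $K_i$. Applying (b) to $2\theta$ gives $A_0\subset2A$.

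If $A_0\ne2A$, then $A_0\subset\langle\sigma^2\rangle$ for some basis $\sigma,\tau$ of $A$. Then $\langle\sigma,\tau^2\rangle/A_0$ is not cyclic, contrary to (a) and (II). So $2A$ acts trivially on $K_i$, and by (I) also on $K_{j-1}$.

By (a) and (II), the group $2A\cong(\mathbb Z/2)^2$ acts on $K_j$ through a cyclic group. So some nontrivial element of $A$ acts trivially on $K_j$. By (I) it acts trivially on $K_\ell=F(Y)$. This contradicts faithfulness. ∎

**Corollary 6.4.** If $\operatorname{char}k=0$ and $p$ is odd, then $c_k(4p^a)\ge p^a+2$.

*Proof.* Put $c=c_k(4p^a)$. Choose $F\supset k(\zeta)$ with a class $\beta$ of period and index $p^a$, for instance a generic symbol. Let $A$ act on $X=\mathrm{SB}(\beta)\times\mathbb P^3$ through the second factor. Let the two generators of $A$ act on $F(x,y)$ by multiplying $x$ and $y$, respectively, by $\zeta$.

Galois descent for the diagonal action gives a form $\mathrm{SB}(\beta)\times X'$ of $X$ over $F(x^4,y^4)$. Here $X'$ is a Severi–Brauer threefold; let $\beta'$ be its class. The classes $\beta$ and $\beta'$ have coprime orders. So this form has a point over exactly the splitting fields of $\beta+\beta'$, a class of index dividing $4p^a$. It therefore has a rational self-map with image of dimension at most $c$.

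Equivalently, there is an $A$-equivariant rational self-map of $\mathbb A^2\times X$ over $\mathbb A^2$ whose image has dimension at most $c+2$. The source is smooth and $X$ is proper, so the map restricts to the divisor $x=0$. The closure of the original image is irreducible and not contained in $x=0$. Hence the restricted map has image of dimension at most $c+1$.

Restrict in the same way to $y=0$. We obtain an equivariant rational map $X\dashrightarrow X$ with image of dimension at most $c$.

Let $Y$ be an equivariant resolution of the closure of this image. It is rationally connected. It maps to $\mathrm{SB}(\beta)$, and equivariantly to $\mathbb P^3$. By Lemma 3.1 and Proposition 6.3,
$$c\ge\dim Y=\delta(Y)+e(Y)\ge(p^a-1)+3.\qquad∎$$

## 7. Proof of Theorems A and B

In every characteristic, $c_k(p^a)=p^a-1$ by Karpenko's theorem. Repeated use of Proposition 2.3 gives
$$c_k(p^am)\ge p^a-1+\Omega(m).$$
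This proves the bound in Theorem B when $\eta_k(m)=0$.

Now let $\operatorname{char}k=0$ and $m\ge3$. For every $n$, the symbol $(x,y)_n$ over $k(\mu_n)(x,y)$ has period and index $n$. So Theorem C and Corollary 6.4 give the following bounds.

- If a prime $q\ge5$ divides $m$, then $c_k(p^aq)\ge(p^a-1)+3$.
- If $3\mid m$, then $c_k(3p^a)\ge(p^a-1)+2$.
- If $4\mid m$, then $c_k(4p^a)\ge(p^a-1)+3$.

At least one of these cases applies. Start from the first that does, and add the remaining prime factors of $m$ using Proposition 2.3. This gives the bound in Theorem B.

For $m=1,2,3,4,6$ in characteristic zero, $\Omega(m)+\eta_k(m)$ equals $0,1,2,3,3$ respectively, which is $s(m)$. The same holds for $m\le2$ in every characteristic. In these cases the lower bound equals the upper bound $s(p^am)$. This proves Theorem B, and Theorem A follows from Proposition 2.2. ∎
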